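# PRISMATIC $F$-CRYSTALS AND $E$-CRYSTALLINE LOCAL SYSTEMS ON SINGULAR FORMAL SCHEMES

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a finite extension of $\mathbf Q_p$, let $K/E$ be complete and discretely valued with perfect residue field, and let $X$ be any formal scheme locally topologically of finite type over $\mathcal O_K$. We classify analytic $F$-crystals on the $\mathcal O_E$-prismatic site of $X$ by filtered $F$-isocrystals together with an étale lattice. No flatness or condition on singularities is needed. When $X$ is normal and flat with local complete intersection generic fibre, we deduce an equivalence with $E$-crystalline local systems; for $X=\operatorname{Spf}\mathcal O_K$ this is a theorem of Pham. For general normal $X$ that equivalence fails, and we determine exactly when the étale realization is fully faithful.

## 1. Introduction

Let $E/\mathbf Q_p$ be finite, with uniformizer $\pi$ and residue field $\mathbf F_q$. Let $K/E$ be a complete discretely valued extension with perfect residue field $k$. By a prism we mean an $\mathcal O_E$-prism in the sense of Marks [Mar23] and Ito [Ito23], and $\varphi$ denotes its lift of the $q$-Frobenius. We write $X_\Delta$ for the site of all bounded prisms over a formal scheme $X$. Our starting point is the following theorem, due to Bhatt–Scholze [BS23] when $E=\mathbf Q_p$.

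**Theorem 1.1** ([Pha23, Theorem 1.5]). *Étale realization identifies prismatic $F$-crystals on $\operatorname{Spf}\mathcal O_K$ with $\mathcal O_E$-lattices in $E$-crystalline representations of $G_K$.*

In higher dimension one uses the following notion of Guo–Reinecke [GR24]. Over $\operatorname{Spf}\mathcal O_K$ it agrees with the one in Theorem 1.1, because bundles on the punctured spectrum of a Breuil–Kisin prism extend uniquely.

**Definition 1.2.** An *analytic $F$-crystal* over a prism $(A,I)$ is a vector bundle $M$ on $U_A=\operatorname{Spec}A\setminus V(\pi,I)$ with an isomorphism $\varphi_M:\varphi^*M[1/I]\simeq M[1/I]$. Compatible families over $X_\Delta$ form the category $\mathrm{Vect}^{\mathrm{an},\varphi}(X_\Delta)$.

For $E=\mathbf Q_p$, crystalline local systems were described prismatically by Du–Liu–Moon–Shimizu [DLMS24] and Guo–Reinecke [GR24] when $X$ is smooth, and by Guo [Guo26, Corollary 6.27] when $X$ is regular. We treat every $E$ and remove all conditions on the singularities.

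**Hypothesis 1.3.** Throughout, $X$ is a $\pi$-adic formal scheme locally topologically of finite type over $\mathcal O_K$. It need not be flat, reduced or a local complete intersection.

A filtered $F$-isocrystal $(\mathcal D,\mathrm{Fil})$ on $X$ defines vector bundles $\mathcal E(\mathcal D,\mathrm{Fil})$ on the relative Fargues–Fontaine curves of perfectoid spaces over $X_\eta$ (see §2). An *étale lattice* for it is an $\mathcal O_E$-local system $T$ on $X_\eta$ with a functorial isomorphism $T\otimes_{\mathcal O_E}\mathcal O\simeq\mathcal E(\mathcal D,\mathrm{Fil})$.

**Theorem 1.4.** *There is a natural equivalence*
$$\mathrm{Vect}^{\mathrm{an},\varphi}(X_\Delta)\simeq\{\text{filtered }F\text{-isocrystals }(\mathcal D,\mathrm{Fil})\text{ on }X\text{ with an étale lattice }T\},$$
*under which $T$ is the étale realization.*

The next theorem addresses when the local system alone suffices, as it does in Theorem 1.1.

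**Theorem 1.5.** *Assume that $X$ is normal and flat over $\mathcal O_K$.*

1. *If $X_\eta$ is a local complete intersection, then étale realization is an equivalence from $\mathrm{Vect}^{\mathrm{an},\varphi}(X_\Delta)$ onto the $E$-crystalline local systems.*
2. *If $X$ is affine and $X_\eta$ is cut out in a polydisc by the ideal $J$, then étale realization is fully faithful if and only if the symbolic power $J^{(n)}$ equals $J^n$ for all $n$.*

Thus the literal analogue of Theorem 1.1 is false for the normal formal scheme of $3\times3$ matrices of rank at most one, where $\det\in J^{(2)}\setminus J^2$. For regular flat $X$, a local system is $E$-crystalline as soon as its classical fibres are (Corollary 5.2).

### 1.1. Sketch of the proof of Theorem 1.4

We first work over a single bounded prism $(A,(d))$. For transversal $A$, Pham showed that passage to $A\langle d/\pi\rangle[1/\pi]$ is fully faithful on $F$-crystals up to isogeny [Pha23, Proposition 1.7], using a contraction lemma of Du–Liu [DL23]. Theorem 3.6 removes transversality and finds the essential image of the analytic $F$-crystals. Its proof descends from the perfection by approximation, in the spirit of Kedlaya's construction of good bases [Ked05].

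This reduces the problem to compatible families of $\varphi$-modules with $\mathbb B^+_{\mathrm{dR}}$-lattices. We cannot assume that $X_\Delta$ has a bounded universal envelope, so we evaluate on rings of Witt vectors, as in the prismatization of Drinfeld [Dri24] and Bhatt–Lurie [BL22]. The $\varphi$-modules yield $\mathcal D$. The lattices are defined on a region in the deformation to the normal cone of $X_\eta$, and we obtain $\mathrm{Fil}$ by contracting this region. A centre for the contraction exists after a split extension, constructed in Appendix A.

Section 2 contains the definitions, and §3 treats a single prism. Theorems 1.4 and 1.5 are proved in §4 and §5.

## 2. Filtered $F$-isocrystals

Both sides of Theorem 1.4 satisfy Zariski descent. We therefore assume $X=\operatorname{Spf}\mathcal O_K\langle x\rangle/(f)$ for finite tuples $x=(x_i)$ and $f=(f_j)$, and put $J=(f)\subset K\langle x\rangle$.

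Let $W$ denote the ramified Witt vectors for $\mathcal O_E$, with operators $F,V$ and projection $w_0:W(S)\to S$. A map from a $\delta$-ring $A$ to an $\mathcal O_E$-algebra $S$ lifts uniquely to a $\delta$-map $w:A\to W(S)$. In any $\delta$-ring, $\pi a=0$ implies $\varphi(a)=0$. See [Mar23, §2] for both facts.

### 2.1. Definitions

**Definition 2.1.** An *enlargement* is a $\pi$-complete, $\pi$-torsion free $\mathcal O_E$-algebra $S$ with an $\mathcal O_E$-map $g:\mathcal O(X)\to S/\pi$, such that the induced map $W(k)\to S$ is topologically of finite type. An *$F$-isocrystal* $\mathcal D$ assigns to each enlargement a finite projective $S[1/\pi]$-module $\mathcal D(S,g)$, compatibly with base change, together with functorial isomorphisms $\mathcal D(S,g^q)\simeq\mathcal D(S,g)$.

Because of the Frobenius structure, it suffices to give $g$ modulo nilpotents. These objects are the convergent $F$-isocrystals of Ogus [Ogu84, §2] on $X_k$ over $W(k)$.

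By base change from large topologically finitely generated subrings, whose bounded torsion can be ignored, we evaluate $\mathcal D$ on any derived $\pi$-complete $W(k)$-algebra $S$ with a $W(k)$-map $\mathcal O(X)\to S/\pi$. We also evaluate it on *thickenings* $(B,\mathfrak b)$. Here $B$ is a Banach $K$-algebra, $\mathfrak b$ is a closed nilpotent ideal, and a continuous $K$-map $\mathcal O(X_\eta)\to B/\mathfrak b$ is given.

**Definition 2.2** (cf. Ogus's $T$-crystals [Ogu94]). A filtration of $\mathcal D(B)$ is *split* if
$$\mathrm{Fil}^i\mathcal D(B)=\bigoplus\nolimits_j\mathfrak b^{\,i-j}D_j$$
for a finite decomposition $\mathcal D(B)=\bigoplus D_j$, where $\mathfrak b^n=B$ for $n\le0$. A *Hodge filtration* consists of a split filtration for each affinoid thickening, such that base change carries splittings to splittings. A *filtered $F$-isocrystal* is an $F$-isocrystal with a Hodge filtration.

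Put $\widehat D=\varprojlim\mathcal D(K\langle x\rangle/J^n)$. By Taylor's formula, a Hodge filtration is the same as a filtration $\mathrm{Fil}^i\widehat D=\bigoplus J^{i-j}D_j$ with $\nabla\mathrm{Fil}^i\subset\mathrm{Fil}^{i-1}\otimes\Omega^1_{K\langle x\rangle}$, and it induces split filtrations on all thickenings. The definition also makes sense over any rigid space $Y\to X_\eta$. For smooth $Y$ it amounts to a Griffiths transversal filtration of $\mathcal D|_Y$ by subbundles.

If $(A,(d))\in X_\Delta$, then $\mathbb B^+_{\mathrm{dR}}(A)=A[1/\pi]^\wedge_d$ is a limit of thickenings. So $\mathrm{Fil}$ defines a lattice
$$\Lambda_{\mathrm{Fil}}(A)=\sum\nolimits_i d^{-i}\,\mathrm{Fil}^i\mathcal D(\mathbb B^+_{\mathrm{dR}}(A))\subset\mathcal D(\mathbb B^+_{\mathrm{dR}}(A))[1/d].$$
Lattices are always finite projective.

### 2.2. Relation with local systems

Let $Z$ be affinoid perfectoid over $E$, and put $A=W(\mathcal O^+(Z)^\flat)$ and $(d)=\ker\theta$. A finite projective $A\langle d/\pi\rangle[1/\pi]$-module $D$ with $\varphi^*D\simeq D$ defines a bundle $\mathcal E(D)$ on the Fargues–Fontaine curve attached to $Z^\flat$ and $E$. A lattice $\Lambda\subset D^\wedge_d[1/d]$ defines a modification $\mathcal E(D,\Lambda)$ along the divisor $Z$.

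For $Z$ over $X_\eta$, taking $D=\mathcal D(A\langle d/\pi\rangle)$ and $\Lambda=\Lambda_{\mathrm{Fil}}(A)$ defines $\mathcal E(\mathcal D)$ and $\mathcal E(\mathcal D,\mathrm{Fil})$. Local systems, lattices and bundles on these curves satisfy v-descent in $Z$ [SW20].

**Definition 2.3.** An $\mathcal O_E$-local system $T$ on $X_\eta$ is *$E$-crystalline* (relative to $X$) if it is *associated* with some $F$-isocrystal $\mathcal D$. This means that there are isomorphisms $T\otimes_{\mathcal O_E}\mathcal O\simeq\mathcal E(\mathcal D)$ away from the divisor $Z$, meromorphic along it and functorial in $Z\to X_\eta$.

For $X=\operatorname{Spf}\mathcal O_K$ this is the notion in Theorem 1.1, by [Pha23, Proposition A.13]. For $E=\mathbf Q_p$, the usual association over $\mathbb B_{\mathrm{cris}}$ gives one in our sense on taking Frobenius invariants.

**Lemma 2.4.** *Let $T$ be associated with $\mathcal D$, and let $Y\to X_\eta$ be a map from a smooth rigid space. There is a unique Hodge filtration over $Y$ with lattice $T\otimes_{\mathcal O_E}\mathbb B^+_{\mathrm{dR}}$. A section of $T$ defines a horizontal section of $\mathrm{Fil}^0\mathcal D|_Y$. Its value at a classical point with residue field $L$ lies in $\mathcal D(W(k_L))^{\varphi=1}$.*

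*Proof.* At such a point, $T[1/\pi]$ is $E$-crystalline with isocrystal $\mathcal D(W(k_L))$ [Pha23, Propositions A.5 and A.13]. By Liu–Zhu [LZ17], a pointwise de Rham local system on a smooth space is de Rham. Thus
$$T\otimes_{\mathbf Z_p}\mathbb B^+_{\mathrm{dR}}=\mathrm{Fil}^0(D_{\mathrm{dR}}(T|_Y)\otimes\mathcal O\mathbb B_{\mathrm{dR}})^{\nabla=0}.$$
Pass to the summand on which the two actions of $E$ agree. The association gives $T\otimes_{\mathcal O_E}\mathcal O\mathbb B_{\mathrm{dR}}\simeq\mathcal D|_Y\otimes\mathcal O\mathbb B_{\mathrm{dR}}$, so this summand of $D_{\mathrm{dR}}(T|_Y)$ is $\mathcal D|_Y$. Uniqueness holds because the lattice at a classical point determines the filtration of the fibre. ∎

## 3. Theory of analytic $F$-crystals over a bounded prism

### 3.1. Preliminaries

We need a class of rings containing the Frobenius twists of bounded prisms.

**Definition 3.1.** A *pair* $(A,d)$ is a $\delta$-ring $A$, classically complete for $\mathfrak m=(\pi,d)$, such that $\delta(d)$ is a unit and $\pi z-d$ is a nonzerodivisor on the $\mathfrak m$-completed polynomial ring $A\langle z\rangle$. Put
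$$S_A=A\langle z\rangle/(\pi z-d),\qquad R_A=S_A[1/\pi],\qquad\varphi(z)=\pi^{q-1}z^q+\delta(d).$$

If $(A,(d))$ is a bounded prism, then each $(A,\varphi^n(d))$ is a pair, since $\varphi^n(d)\equiv d^{q^n}\bmod\pi$. The ring $S_A$ is derived $\pi$-complete, but it may have torsion and need not be separated. We use the same notation for subsets of $A$ or $S_A$ and their images in $R_A$. The element $\varphi(d)=\pi\varphi(z)$ is a unit of $R_A$.

Definition 1.2 applies to pairs. An $F$-crystal over $R_A$ is a finite projective module $N$ with $\varphi^*N[1/d]\simeq N[1/d]$.

For $0\le j\le m$ we have
$$\pi^mS_A\subset\mathfrak m^m+\pi^{m-j}d^jS_A,\qquad\varphi(\pi^mS_A)\subset\mathfrak m^m+d^{2m+1}S_A.\tag{3.1}$$
The first inclusion follows by expanding in $z$. For the second, put $s=\pi^{q-1}z^q\in dS_A$. Elements of $\varphi(S_A)$ are series in $s$, and $\pi^ms^i=\pi^{m-i}d^{qi}$ for $i\le m$, while $\pi^ms^{m+1}=d^{qm}s$.

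Suppose that $A$ is a *transversal* prism, meaning that $A/d$ is $\pi$-torsion free. Then $S_A$ is $\pi$-complete and has no $\pi$-torsion or $d$-torsion, $A\subset S_A$, and
$$A\cap d^mR_A=d^mA,\qquad A\cap\pi^mS_A=\mathfrak m^m.\tag{3.2}$$
See [Pha23, Lemma 4.11]; the last equality follows by induction from $S_A/\pi=(A/\mathfrak m)[z]$. In particular $A$ is closed in $S_A$. Every pair is a quotient of a transversal prism, namely the completion of a free $\delta$-algebra over $\mathcal O_E\{d,\delta(d)^{-1}\}$.

The first lemma is a quantitative form of [Pha23, Proposition 4.13].

**Lemma 3.2.** *Let $A$ be transversal, and let $B,C$ be matrices over $A$. If $Y$ has entries in $A+\pi^hS_A$ and $d^hY=B\varphi(Y)C$, then $Y$ has entries in $A$.*

*Proof.* Suppose that the entries lie in $A+\pi^mS_A$ with $m\ge h$. By (3.1) and (3.2), they lie in $A+d^{2m+1-h}S_A\subset A+\pi^{m+1}S_A$. Now use that $A$ is closed. ∎

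**Lemma 3.3.** *Let $(A,d)$ be any pair and let $B\in M_n(A)$. Both $d$ and $d^h-B\varphi$ act by quasi-isomorphisms on the cone of $A[1/\pi]^n\to R_A^n$.*

*Proof.* The cone of $A\to S_A$ is represented by the complex of completed free modules
$$C_A=\bigl[A\langle z\rangle\xrightarrow{\ \pi z-d\ }A\langle z\rangle/A\bigr].$$
Choose a map $A'\to A$ with $A'$ transversal. Then $C_A$, with its Frobenius, is the completed base change of $C_{A'}$. The latter resolves the separated module $H=S_{A'}/A'$.

By (3.1) and (3.2), $d$ is injective on $H$, $\pi H\subset dH$, and $\varphi(d^hH)\subset d^{2h+1}H$. Thus $\pi=d\vartheta$ and $\varphi\circ d^h=d^{2h+1}\psi$ on $H$, with $\vartheta$ linear and $\psi$ semilinear. Lift these operators to $C_{A'}$, where the identities hold up to linear and semilinear homotopies, and base change to $A$.

The first identity makes $d$ invertible up to homotopy on $C_A[1/\pi]$. The second gives
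$$(d^h-B\varphi)\circ d^h\simeq d^{2h}(1-dB\psi).$$
Finally, $1-dB\psi$ is termwise bijective because $dB\psi$ raises the $\mathfrak m$-adic order. ∎

In particular, $A[1/\pi]\to R_A$ is bijective on $d$-power torsion and modulo powers of $d$. Beauville–Laszlo gluing [Sta, Tag 0BNI] therefore applies: finite projective $A[1/\pi]$-modules are equivalent to such modules over $A[1/\pi d]$ and $R_A$, identified over $R_A[1/d]$.

**Lemma 3.4.** *Let $(A,d)$ be a pair. Let $G_0\in\mathrm{GL}_n(A[1/d])$ be such that $d^hG_0^{\pm1}$ come from $M_n(A)$. Let $m>2h$ and $G=UG_0$ with $U\in1+\pi^mM_n(S_A)$. Then there are $g\in1+\pi^mM_n(S_A)$ and $b\in\mathrm{GL}_n(A)$ with $g^{-1}G\varphi(g)=G_0b$.*

*Proof.* Let $\Gamma,H\in M_n(A)$ represent $d^hG_0$ and $d^hG_0^{-1}$. It suffices to find $Z\in\pi^mM_n(S_A)$ and $b\in1+\mathfrak m^mM_n(A)$ such that
$$g=U(1+\Gamma ZH)\quad\text{satisfies}\quad\varphi(g)=(1+d^{2h}Z)b.$$
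We solve this for arbitrary $\Gamma$ and $H$, using no relation between them. By lifting the data, we may therefore assume that $A$ is transversal.

Put $\epsilon=\varphi(g)-(1+d^{2h}Z)b$. Start with $Z=0$ and $b=1$. By (3.1), for $i=m$ we can write
$$\epsilon=\beta+d^{2h}\zeta,\qquad\beta\in\mathfrak m^iM_n(A),\quad\zeta\in\pi^{i+1}M_n(S_A).$$
Replacing $(Z,b)$ by $(Z+\zeta,b+\beta)$ changes $\epsilon$ to
$$\varphi(U\Gamma\zeta H)-d^{2h}\bigl(Z\beta+\zeta(b+\beta-1)\bigr).$$
By (3.1), this has the same form with $i+1$ in place of $i$. The iteration converges to a solution. ∎

### 3.2. Full faithfulness

A *valued point* of $U_A$ is a continuous map $A\to\mathcal O_C$ not killing $\mathfrak m$, where $C$ is a complete algebraically closed nonarchimedean field. Every nonempty closed subset of $U_A$ contains one. Indeed, realize a specialization into $V(\mathfrak m)$ by a valuation ring, and pass to the rank one subquotient in which $\mathfrak m$ is nonzero and proper. A valued point of characteristic $p$ lifts to a map $A\to W(\mathcal O_C)$, whose target is a transversal perfect prism.

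For square matrices $a,b$ of the same size, put
$$G(a,b)=\begin{pmatrix}a&ab-1\\1&b\end{pmatrix},\qquad\text{so that}\qquad G(a,b)^{-1}=\begin{pmatrix}b&1-ba\\-1&a\end{pmatrix}.$$

**Proposition 3.5.** *Let $M,M'$ be analytic $F$-crystals over a pair $(A,d)$.*

1. *$M$ is a quotient of an analytic $F$-crystal with free underlying bundle.*
2. *$\operatorname{Hom}(M,M')$ is $\pi$-torsion free, and $\operatorname{Hom}(M,M')[1/\pi]=\operatorname{Hom}(M\otimes R_A,M'\otimes R_A)$.*
3. *A morphism that vanishes at all valued points of characteristic $p$ is divisible by $\pi$.*

*Proof.* (1) Compare [Pha23, Lemma 4.16]. Since $U_A$ is quasi-affine, there is a surjection $s:\mathcal O^l\to M$. Choose matrices $a,b$ over $A[1/d]$ with
$$sa=\varphi_M\circ\varphi^*s,\qquad(\varphi^*s)\,b=\varphi_M^{-1}\circ s.$$
Then $(s,0):\mathcal O^{2l}\to M$ is equivariant for the Frobenius matrix $G(a,b)$.

(2) Using internal Hom, we may consider invariant sections of $M$. Frobenius pullback kills sections killed by $\pi$. So an invariant section killed by $\pi$ vanishes after inverting $d$, as well as after inverting $\pi$, and is zero.

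By (1) and duality there is a locally split exact sequence $0\to M\to L^0\to L^1$ with $L^0,L^1$ free. So we may assume that $M$ is free, with matrix $d^{-h}B$. Its invariants over $A[1/\pi]$ or $R_A$ form the union over $j$ of the kernels of $d^{h+j}-d^jB\varphi$. These kernels agree by Lemma 3.3.

(3) Let $s$ be such an invariant section. The ideal of its zero scheme in $(A/\pi)[1/d]$ is finitely generated and equal to its own Frobenius power, so it is generated by an idempotent. The nonvanishing locus is thus closed in $U_A$. It has no valued points, so it is empty.

Hence $s=\pi s'$ for a section $s'$ on $U_A$. The section $\epsilon=\varphi_M(\varphi^*s')-s'$ of $M[1/d]$ is killed by $\pi$, so it extends to $U_A$ and $\varphi^*\epsilon=0$. Then $s'+\epsilon$ is invariant and $\pi(s'+\epsilon)=s$. ∎

### 3.3. Descent from the perfection

Let $(A,(d))$ be a bounded prism. Since $\varphi(d)\in R_A^\times$, Beauville–Laszlo gluing shows that
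$$N\longmapsto(D,\Lambda)=(\varphi^*N,\ N^\wedge_d)\tag{3.3}$$
identifies $F$-crystals over $R_A$ with finite projective modules $D$ equipped with $\varphi^*D\simeq D$ and a lattice $\Lambda\subset D^\wedge_d[1/d]$.

Let $\widetilde A$ be the completed perfection of $A$, and let $Z_A$ be the generic fibre of the perfectoid ring $\widetilde A/d$. Write $\mathcal E(N)=\mathcal E(D,\Lambda)$ on the curve attached to $Z_A$. The étale realization $T(M)$ is the local system on $Z_A$ attached to the étale $\varphi$-module $M\otimes\widetilde A[1/d]^\wedge_\pi$ [Mar23].

**Theorem 3.6.** *The functor $M\mapsto(M\otimes R_A,T(M))$ is an equivalence from analytic $F$-crystals over $A$ to the category of $F$-crystals $N$ over $R_A$ equipped with an $\mathcal O_E$-local system $T$ on $Z_A$ and an isomorphism $T\otimes\mathcal O\simeq\mathcal E(N)$.*

*Proof. Step 1: perfect prisms.* First let $A=W(\mathcal O^+(Z)^\flat)$, and let $\mathcal Y$ be the analytic locus of $\operatorname{Spa}A$. We use two known results.

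- Shtukas on $\mathcal Y_{[0,\infty)}$ with a leg at $d=0$ are equivalent to local systems $T$ with a modification of $T\otimes\mathcal O$ along $Z$ on the curve. The modified bundle is the descent of the shtuka near $\infty$. See [SW20, §23.3] and [PR24, §2.5].
- Pullback identifies vector bundles on $U_A$ and on $\mathcal Y$ [Ked20, Theorem 3.8]. For general $E$, apply that theorem to bundles with $\mathcal O_E$-action and check local freeness at valued points.

The first result supplies the isomorphism $T(M)\otimes\mathcal O\simeq\mathcal E(M\otimes R_A)$. Conversely, $(N,T)$ gives a shtuka, which glues with $N$ on $\{|d|\le|\pi|\}$ to a bundle on $\mathcal Y$. The second result algebraizes this bundle and its meromorphic Frobenius.

Now let $A=W(\mathcal S)$ be any perfect prism. Let $\mathcal S^+$ be the integral closure of $\mathcal S$ in $\mathcal S[1/d]$. The radical $\mathfrak n$ of $d\mathcal S$ maps isomorphically onto the radical of $d\mathcal S^+$, so
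$$A=W(\mathcal S^+)\times_{W(\mathcal S^+/\mathfrak n)}W(\mathcal S/\mathfrak n).$$
This Milnor square remains one after localization. It also remains one after applying $R_{(-)}$, which is computed by derived completion and the cone of $\pi z-d$. On the two crystalline corners we have $U=\operatorname{Spec}R$ and $Z=\emptyset$. Milnor patching of projective modules now proves the theorem for $A$.

For general $A$, full faithfulness follows from Proposition 3.5. Fix $(N,T)$, and let $\widetilde M$ be the corresponding object over $\widetilde A$.

*Step 2: approximating generators.* Let $(A_n,d)$ denote the pair $(A,\varphi^n(d))$, regarded as an $A$-algebra through $\varphi^n$. Write $S_n,R_n$ for its rings and put $N_n=N\otimes R_n$. Since $S_A/\pi^m$ depends only on $A/\mathfrak m^m$, we have
$$\varinjlim A_n/\mathfrak m^m=\widetilde A/\mathfrak m^m,\qquad\varinjlim R_n/\pi^mS_n=R_{\widetilde A}/\pi^mS_{\widetilde A}.\tag{3.4}$$
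We increase $n$ whenever necessary. Idempotents of $\widetilde A[1/\pi]$ come from $A$, so we may assume that $\widetilde M$ has constant rank $r$. By (3.4), the same is then true of $N_n$.

Choose a surjection $\tilde s:\mathcal O^l\to\widetilde M$. For some $c$, the maps $\Phi=d^c\varphi_N$ and $\Psi=d^c\varphi_N^{-1}$ have no poles, and there are matrices $\tilde a,\tilde b$ over $\widetilde A$ with
$$\tilde s\tilde a=\Phi\circ\varphi^*\tilde s,\qquad(\varphi^*\tilde s)\,\tilde b=\Psi\circ\tilde s.\tag{3.5}$$
As in Proposition 3.5, we obtain a surjection $\tilde\sigma=(\tilde s,0):\widetilde L\to\widetilde M$ from a free object.

Realize $N$ as a summand of a free module, so that maps become matrices. Below, "close" means congruent modulo $\pi^mS$, where $m$ can be prescribed arbitrarily.

By (3.4), choose $s:R_n^l\to N_n$ close to $\tilde s$, and $\rho:N_n\to R_n^l$ close to a fixed right inverse of $\tilde s$ over $R_{\widetilde A}$. Then $s\rho$ is close to $1$, hence invertible, and we can arrange $s\rho=1$. Choose $a_0,b_0$ over $A_n$ close to $\tilde a,\tilde b$, and put
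$$a=a_0+\rho\,(\Phi\,\varphi^*s-sa_0),\qquad b=b_0+(\varphi^*\rho)\bigl(\Psi s-(\varphi^*s)b_0\bigr).$$
Then $(s,a,b)$ satisfies (3.5) exactly, and $a,b$ are close to $a_0,b_0$. By (3.1) we can adjust $a_0,b_0$ so that $a-a_0$ and $b-b_0$ have entries in $d^{4c}\pi^mS_n$.

Apply Lemma 3.4 with $h=2c$ to
$$G=G(a/d^c,b/d^c),\qquad G_0=G(a_0/d^c,b_0/d^c).$$
It gives a free analytic $F$-crystal $L$ over $A_n$ and an equivariant surjection
$$\sigma=(s,0)g:L\otimes R_n\to N_n$$
close to $\tilde\sigma$. The Frobenius matrix of $L$ and its inverse have poles of order at most $2c$, whatever precision was prescribed.

The same argument for the dual gives a locally split injection $\tilde\iota:\widetilde M\to\widetilde L'$ into a free object. It also gives an equivariant map $\iota:N_n\to L'\otimes R_n$ close to $\tilde\iota$, which is a split injection of modules.

*Step 3: an integral model over $A_n$.* Consider a valued point of characteristic $p$ and its lift $\widetilde A\to W(\mathcal O_C)$. The matrices $\iota\sigma$, $\iota\tilde\sigma$ and $\tilde\iota\sigma$ are close to $\tilde\iota\tilde\sigma$, which has entries in $W(\mathcal O_C)$. They are equivariant for Frobenius matrices with fixed pole bounds. By Lemma 3.2, all four have entries in $W(\mathcal O_C)$, and by (3.2) they are congruent modulo $\mathfrak m^m$. Proposition 3.5 then shows that $Y=\iota\sigma$ comes from a morphism $L\to L'$ over $A_n$, and that $\bigwedge^{r+1}Y=0$.

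The $r\times r$ minors of $\tilde\iota\tilde\sigma$ generate the unit ideal of $\widetilde A[1/d]$. So there is a fixed $m_0$ such that, at each valued point of characteristic $p$, some minor has absolute value at least $|d|^{m_0}$. If $m>m_0$, then $Y$ has rank $r$ at all these points.

At a valued point with $|d|\le|\pi|$, the rank is $r$ because the point factors through $R_n$. If $|d|>|\pi|>0$, equivariance shows that composing the point with $\varphi$ preserves the rank. Since $|\varphi(d)|\le\max(|d|^q,|\pi|)$, iteration leads to the previous case.

Thus $Y$ has constant rank on $U_{A_n}$. Its image $M_n$ is an analytic $F$-crystal with $M_n\otimes R_n\simeq N_n$.

At each geometric point of $Z_A$ of rank one, integrality of $\tilde\iota\sigma$ and $\iota\tilde\sigma$ gives $\sigma(T(L))\subset T$ and $\iota(T)\subset T(L')$. The composite has rank $r$ modulo $\pi$. Hence $T(M_n)=\sigma(T(L))=T$.

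*Step 4: from $A_n$ to $A$.* By induction it suffices to treat $n=1$, with $(A,d)$ now any of the pairs above. Let $\phi:R_A\to R_1$ be induced by $\varphi$, and let $j:R_1\to R_A$ be induced by the identity of $A$. Their two composites are the Frobenius maps. Write $\alpha:M_1\otimes R_1\simeq\phi^*N$ for the given isomorphism.

Glue $M_1[1/d]$ to $N$ along $\varphi_N\circ j^*\alpha$, where $d$ is the original element of $A$. This gives a bundle $M$ on $U_A$, with isomorphisms $\beta:M_1[1/d]\simeq M[1/d]$ and $\kappa:M\otimes R_A\simeq N$.

After inverting $\varphi(d)$, define $\gamma=\varphi_{M_1}\circ(\varphi^*\beta)^{-1}:\varphi^*M\to M_1$. Since $\alpha$ is equivariant, $\gamma$ agrees over $R_1[1/\varphi(d)]$ with the isomorphism $\alpha^{-1}\circ\phi^*\kappa$. Gluing for the pair $(A,\varphi(d))$ therefore extends $\gamma$ to an isomorphism on $U_A$.

Set $\varphi_M=\beta\gamma$. Then $\kappa$ and $\gamma$ are equivariant, so $M$ induces both $N$ and $M_1$, and hence also $T$. ∎

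## 4. Analytic prismatic $F$-crystals and filtered $F$-isocrystals

### 4.1. Preliminaries on framed prisms

Let $e(u)$ be the Eisenstein polynomial over $W(k)$ of a uniformizer $\pi_K$ of $K$. Put $P=W(k)[[u]]\langle x\rangle$, with $\delta(u)=\delta(x_i)=0$, and $d=e(u)$. Choose lifts $\tilde f_j\in P$ of the $f_j$, so that $\mathcal O(X)=P/(d,\tilde f)$.

A *framing* of $(A,I)\in X_\Delta$ is a $\delta$-map $P\to A$ lifting the structure map. The distinguished element $d$ then generates $I$. Let $\mathcal C\subset X_\Delta$ be the full subcategory of objects admitting a framing.

If $I$ is principal and $u_0,x_0\in A$ lift $\pi_K,x$, the envelope $A[u,x]\{(u-u_0)/I,(x-x_0)/I\}^\wedge$ is a flat cover of $A$ [Ito23, Proposition 2.6.6]. So $\mathcal C$ is a covering sieve. Vector bundles on $U_A$ satisfy $(\pi,I)$-completely flat descent [Mat22, Theorem 7.8]. We may therefore compute $\mathrm{Vect}^{\mathrm{an},\varphi}(X_\Delta)$ on $\mathcal C$.

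### 4.2. The isocrystal

**Proposition 4.1.** *The functor $\mathcal D\mapsto(\mathcal D(S_A))_{A\in\mathcal C}$ identifies $F$-isocrystals with compatible families of finite projective $R_A$-modules $D(A)$ equipped with $\varphi^*D(A)\simeq D(A)$.*

*Proof.* For an enlargement $(S,g)$, the map $a\mapsto[g(a)]^q$ from $\mathcal O(X)$ to $W(S)/\pi$ makes $(W(S),(\pi))$ an object of $\mathcal C$. Given a family $D$, set
$$\mathcal D(S,g)=D(W(S))\otimes_{w_0}S[1/\pi].$$
The Witt vector Frobenius is a morphism from the object attached to $g$ to the one attached to $g^q$. This makes $\mathcal D$ an $F$-isocrystal. If $D$ came from an $F$-isocrystal, the construction returns its Frobenius pullback. It remains to identify $D(A)$ with $\mathcal D(S_A)$.

We use a form of Dwork's trick. Let $C$ be a derived $\pi$-complete $\delta$-ring. Let $\alpha_i:A_i\to C$, for $i=1,2$, be $\delta$-maps from framed objects. Assume that they agree on $P$ and send $d$ to $\pi\epsilon$ with $\epsilon$ a unit. We claim that
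$$A'=\{(a_1,a_2)\in A_1\times A_2:\varphi\alpha_1(a_1)=\varphi\alpha_2(a_2)\}$$
is an object of $\mathcal C$.

It is a derived complete $\delta$-$P$-algebra on which $d$ is injective. Write $\Delta(a_1,a_2)=\alpha_1(a_1)-\alpha_2(a_2)$. Suppose that $da=\pi^ca'$ with $a\in A_1\times A_2$, $a'\in A'$ and $c\ge1$. Then $\epsilon\Delta(a)-\pi^{c-1}\Delta(a')$ is killed by $\pi$, hence by $\varphi$. So $a\in A'$. This shows that a common torsion bound $c\geq1$ for the $A_i/d$ is also one for $A'/d$. Similarly, $\Delta(da)=0$ implies $a\in A'$. Hence $\tilde f_j\in dA'$, which proves the claim.

Evaluating $D$ on $A'$ and using its Frobenius gives an isomorphism
$$\alpha_1^*D(A_1)\simeq\alpha_2^*D(A_2)\quad\text{over }C[1/\pi].\tag{4.1}$$
It is $\varphi$-equivariant and functorial in $A_1,A_2,C$. A second pair of compatible framings defines the same object $A'$, because the last argument puts the differences of the coordinates in $dA'$.

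Now frame $A\in\mathcal C$, and put $S'=S_A/S_A[\pi^l]$. Let $S_0\subset S'$ be a topologically finitely generated $P$-subalgebra containing $z$ and the $\tilde f_j/d$. For large $l$ it is $\pi$-torsion free, and so is an enlargement. Since $w(d)-\pi[z]\in VW(S_0)$, we have $Fw(d)=\pi\epsilon$, where $w_0(\epsilon)=\varphi(z)$ is a unit.

Apply (4.1) to $Fw:A\to W(S')$ and $W(S_0)\to W(S')$, and base change along $w_0$. This gives
$$D(A)\simeq\varphi^*D(A)\simeq\mathcal D(S_A).$$
Enlarging $S_0$ and $l$ shows that the isomorphism is independent of choices and natural in $A$. It respects Frobenius: since $W(\varphi)\circ w=F\circ w$, the pullbacks of (4.1) along $W(\varphi)$ and along $F$ both give the comparison attached to $F^2w$. ∎

### 4.3. Lattices on charts

Fix $\mathcal D$ and a compatible family of lattices $\Lambda(A)\subset\mathcal D(\mathbb B^+_{\mathrm{dR}}(A))[1/d]$ for $A\in\mathcal C$. We first extend $\Lambda$ to certain rings without Frobenius.

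A *test ring* is a $\pi$-complete, $\pi$-torsion free $\mathcal O_K$-algebra $S$ with a nonzerodivisor $t$, such that $S/t$ has bounded $\pi$-power torsion. Put $\mathbb B_S=S[1/\pi]^\wedge_t$, and let $\bar S$ be the image of $S$ in $\mathbb B_S/t$.

For $\tau=t/\pi^N$ with $N$ large, the completion $S[\tau]^\wedge$ is a test ring with the same $\mathbb B_S$, and $S[\tau]^\wedge/\tau=\bar S$. We call this operation *shrinking*. After shrinking, $S$ contains any given element of $S[1/\pi]$ whose class modulo $t$ lies in $\bar S$. An element that is nilpotent modulo $t$ becomes integral over $S$, and can be adjoined without changing $\mathbb B_S$. We use these operations freely.

By dévissage in powers of $t$, we have the following principle.

> (I) If $\mathbb B_S/t\to\mathbb B_{S'}/t$ is injective, two lattices that agree over $\mathbb B_{S'}$ are equal.

Write $\tilde f\equiv f+d\,f^*\bmod d^2$ in $P[1/\pi]^\wedge_d=K\langle x\rangle[[d]]$, with $f^*$ a tuple in $K\langle x\rangle$. For a $\pi$-torsion free $\mathcal O(X)$-algebra $B$, define a set of tuples in $B[1/\pi]$ by
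$$\mathbb D(B)=\{w_0(Y)-f^*:\ Y\text{ is a tuple in }W(B)\text{ with }w(d)Y=w(\tilde f)\}.$$
The equation is linear in $Y$, so $\mathbb D(B)$ is stable under affine combinations with coefficients in $B$. It is also stable under translation by tuples in $\pi B$, since $w(d)\in VW(B)$ kills $\pi-V(1)$.

A *chart* $(S,t,x)$ is a test ring with a tuple $x$ such that $f(x)\in tS[1/\pi]$ and
$$f(x)/t\bmod t\ \in\ \mathbb D(\bar S).$$
After shrinking, Hensel's lemma gives $u\in S$ near $\pi_K$ with $e(u)=t$. This defines $P\to S$ with $d\mapsto t$.

We will use the inclusion
$$W(\pi^2\mathfrak a)\subset\pi W(\mathfrak a)\quad\text{for any ideal }\mathfrak a.\tag{4.2}$$
It follows from $[\pi^2]\in\pi W(\mathcal O_E)$. The latter holds by the ghost component criterion, since $2q^n-1\ge n+1$ for all $n\ge0$.

**Lemma 4.2.**

1. *After shrinking, a chart defines an object $(W(S),(w(d)))$ of $\mathcal C$ with $\mathbb B^+_{\mathrm{dR}}(W(S))=\mathbb B_S$. It therefore has a functorial lattice $\Lambda(S,t,x)$.*
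2. *Every $A\in\mathcal C$ maps to such an object, inducing an isomorphism on $\mathbb B^+_{\mathrm{dR}}$.*
3. *Charts $(S,t,x)$ and $(S,t',x')$ with $u'-u$ and $x'-x$ in $\pi tS$ have the same lattice.*
4. *Charts $(S,t,x)$ and $(S,t,x')$ with $x'-x\in tS[1/\pi]$ have the same lattice.*

*Proof.* (1) We may assume that $t\in\pi S$ and $S/\tau=\bar S$. As in the proof of Proposition 4.1, $Fw(d)$ is $\pi$ times a unit. So $w(d)$ is a nonzerodivisor, and there is an exact sequence
$$0\to W(S)/\pi\xrightarrow{V}W(S)/w(d)\to S/t\to0.$$
Thus $W(S)$ is a bounded prism with the asserted $\mathbb B^+_{\mathrm{dR}}$.

It remains to see that $w(d)$ divides $w(\tilde f)$. After shrinking, lift the given solution over $\bar S$ to $Y$ over $S$ with $t\,w_0(Y)=\tilde f$. Then $w(\tilde f)-w(d)Y=V(h)$ with $h\in W(\tau S)$. Shrink again so that the original $\tau$ lies in $\pi^2S$. By (4.2), we have $h=F(w(d))h'$ for some $h'$. Hence $V(h)=w(d)V(h')$.

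(2) Take $S=A[d/\pi^N]^\wedge$ for large $N$, forming $A[d/\pi^N]$ inside $A[1/\pi]$. It is an $\mathcal O_K$-algebra by Hensel's lemma. With $t=d$ it is a chart, using $Y=w(\tilde f/d)$. The required map is $w:A\to W(S)$.

(3) The differences $[u']-[u]$ and $[x_i']-[x_i]$ vanish in $W(\bar S)$. Every element of $\pi\bar S$ is $w_0(Y)$ for some $Y$ with $w(d)Y=0$. The argument of (1) therefore shows that, after shrinking, $w(d)$ divides these differences. So the two charts define the same object of $\mathcal C$.

(4) Since $\mathbb D$ is stable under affine combinations, $(S\langle\lambda\rangle,t,x+\lambda(x'-x))$ is a chart. By (3), its lattice agrees with the one pulled back from $(S,t,x)$ after the substitution $\lambda\mapsto\pi^N\lambda$, for large $N$. By (I), the two lattices already agree. Now set $\lambda=1$. ∎

### 4.4. The Hodge filtration

Write $df(v)=(\sum_iv_i\,\partial f_j/\partial x_i)_j$. Call a tuple $v$ in an affinoid thickening $(B,\mathfrak b)$ *good* if $df(v)\in\mathbb D(B_0)$ for some ring of definition $B_0$ of $B/\mathfrak b$. The following is proved in Appendix A.

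**Proposition 4.3.** *For some $N$ there is an affinoid algebra $Q$ over $\mathcal T=K\langle x,f/\pi^N\rangle$ with the following properties.*

- *It is a Weierstrass localization of a Tate algebra over a finite free $\mathcal T$-algebra.*
- *There is a continuous $\mathcal T$-linear map $\mu:Q\to\mathcal T$ with $\mu(1)=1$.*
- *There is a tuple $v$ in $Q$ that is good for $Q/JQ$.*

**Proposition 4.4.** *There is a unique Hodge filtration with $\Lambda=\Lambda_{\mathrm{Fil}}$. A morphism of $F$-isocrystals respects Hodge filtrations if and only if it respects their lattices.*

*Proof. Step 1: construction.* Let $(B,\mathfrak b)$ be an affinoid thickening, with lifts $x$ of the coordinates and a good tuple $v$. For a large ring of definition $B_0$, put
$$S=B_0[[t]]\bigl[(\mathfrak b\cap B_0)/t\bigr].$$
After shrinking, $(S,t,x+tv)$ is a chart. Indeed, modulo $t$ we have $f(x+tv)/t\equiv df(v)+f(x)/t$, and the last term lies in $\pi\bar S$ when $B_0$ is large. We call it a *Rees chart*. Here $\mathbb B_S=\prod_it^{-i}\mathfrak b^i$.

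By Lemma 4.2(3), its lattice is stable under the automorphism $t\mapsto(1+\pi^l)t$ for large $l$. This automorphism has distinct eigenvalues on the powers of $t$. Therefore
$$\Lambda(S,t,x+tv)=\prod\nolimits_it^{-i}\,\mathrm{Fil}^i\mathcal D(B)$$
for a unique filtration of $\mathcal D(B)$.

This filtration is split. The reduction of the lattice modulo $(t,\mathfrak b/t)$ is a graded projective $B/\mathfrak b$-module. Lift its pieces to projective $B$-modules $D_j$ mapping to $\mathrm{Fil}^j$. Nakayama's lemma identifies $\bigoplus t^{-j}D_j\otimes\mathbb B_S$ with the lattice. By Lemma 4.2(4), the filtration is independent of $x$ and $v$. It is also compatible with base change.

For an arbitrary affinoid thickening, choose lifts $x$. Then $B'=B\widehat\otimes_{\mathcal T}Q$ is faithfully flat over $B$ and has a good tuple. The two pullbacks of its filtration to $B'\widehat\otimes_BB'$ agree. Coherent modules descend along faithfully flat maps of affinoids [BG98], so the filtration descends to $\mathcal D(B)$. Its Rees module is projective by faithful flatness, so it is split by the argument above.

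We obtain a Hodge filtration, and it is the only one with $\Lambda=\Lambda_{\mathrm{Fil}}$ on Rees charts. This description also proves the assertion about morphisms.

*Step 2: a split extension.* By Lemma 4.2(2), it remains to compare the two lattices on an arbitrary chart $(S,t,x)$. Shrink so that $S/\tau=\bar S$ and $S$ is an algebra over $\mathcal T_0=\mathcal O_K\langle x,f/\pi^N\rangle$. Choose a ring of definition $Q_0$ of $Q$ over $\mathcal T_0$ whose image in $Q/JQ$ witnesses that $v$ is good.

Let $S_1$ be the image of $S\otimes_{\mathcal T_0}Q_0$ in its localization at $\pi\tau$. Let $S_2$ be the $\pi$-adic completion of $S_1[1/\pi]\cap S_1[1/\tau]$. The sequence $(\tau,\pi)$ is regular on this intersection, so $(S_2,t,x)$ is a chart.

Since $S[1/\pi]\cap S[1/\tau]=S$, the map $\mu$ induces an $S$-linear map $S_2\to\pi^{-c}S$ with $1\mapsto1$, for some $c$. By (I), we may replace $S$ by $S_2$. We can thus assume that $Q_0$ maps to $S$.

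*Step 3: contraction.* Let $S'$ be the $\pi$-adic completion of $S[\lambda,\tau']/(\lambda\tau'-\tau)$, and put $t'=t/\lambda$. Then $S'/\tau'=\bar S\langle\lambda\rangle$. After shrinking, put $x_\lambda=x+(1-\lambda)t'v$. Modulo $t'$ we have
$$f(x_\lambda)/t'\equiv\lambda\,f(x)/t+(1-\lambda)\,df(v).$$
So $(S',t',x_\lambda)$ is a chart. It specializes to the original chart at $\lambda=1$.

For each $n$, the quotient $S'/\lambda^n$ is a test ring with reduction $\bar S[\lambda]/\lambda^n$. After inverting $\pi$, the ideal $J$ maps into $(\lambda t')$. So, after adjoining finitely many nilpotent elements, the Rees chart of $(Q/J^nQ,J)$ maps to the chart $(S'/\lambda^n,t',x+t'v)$. Hence $\Lambda=\Lambda_{\mathrm{Fil}}$ there.

By Lemma 4.2(4), equality also holds on $(S'/\lambda^n,t',x_\lambda)$. As $\bar S\langle\lambda\rangle$ injects into $\bar S[[\lambda]]$, the dévissage behind (I) gives equality on $S'$. Set $\lambda=1$. ∎

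### 4.5. Proof of Theorem 1.4

By §4.1, Theorem 3.6 and (3.3), an analytic $F$-crystal on $X$ is a compatible family $(D(A),\Lambda(A),T_A)_{A\in\mathcal C}$ with isomorphisms $T_A\otimes\mathcal O\simeq\mathcal E(D(A),\Lambda(A))$. Propositions 4.1 and 4.4 identify the first two entries with a filtered $F$-isocrystal.

The spaces $Z_A$ include all affinoid perfectoids over $X_\eta$ on which $\pi_K$ and the $x_i$ have compatible $q$-power roots. These form a covering sieve for the v-topology. So the remaining data are exactly an étale lattice. None of the constructions of $\mathcal D$, $\Lambda_{\mathrm{Fil}}$ and $T$ depends on the presentation, and the equivalences glue over affine opens. ∎

## 5. $E$-crystalline local systems

In this section $X$ is normal and flat over $\mathcal O_K$. Fix a projective resolution $Y\to X_\eta$ that is an isomorphism over the smooth locus $X_\eta^{\mathrm{sm}}$. It is a v-cover.

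### 5.1. Full faithfulness

**Lemma 5.1.** *Let $T$ be associated with $\mathcal D$, and let $s$ be a section of $T$. The section $\sigma$ over $X_\eta^{\mathrm{sm}}$ given by Lemma 2.4 comes from a Frobenius invariant section of the isocrystal $\mathcal D$.*

*Proof.* Let $z\in X(\bar k)$. After a finite unramified extension of $K$, we may assume that $z$ is rational, and that its tube contains a smooth classical point $a$ whose field has residue field $k$.

The tube is the generic fibre of the normal ring $\widehat{\mathcal O}_{X,z}$. It is therefore normal and connected [dJ95, §7.3], so its smooth locus is connected. On the tube, $\mathcal D$ is the trivial connection with fibre $\mathcal D(W(k),z)$, and $\sigma(a)$ is a Frobenius invariant element $\sigma_z$ of this fibre. The horizontal section $\sigma-\sigma_z$ vanishes at $a$, hence on the whole smooth locus of the tube.

Let $\mathcal U$ be the tube of $X_k$ in a smooth formal $W(k)$-scheme. Let $\mathcal U'\subset\mathcal U\times X^{\mathrm{sm}}_\eta$ be the open subspace of pairs with equal specialization. The projection $\mathcal U'\to\mathcal U$ is smooth. It is surjective, because $X$ is flat and $X_\eta^{\mathrm{sm}}$ is dense, also after extension of the ground field.

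On $\mathcal U'$, the pullbacks of $\mathcal D$ from the two factors are identified. The two pullbacks of $\sigma$ to the reduced space $\mathcal U'\times_{\mathcal U}\mathcal U'$ agree at classical points, by the preceding discussion. So $\sigma$ descends to $\mathcal U$, with value $\sigma_z$ at points specializing to $z$. This description of its values shows that it is compatible with the stratification and with Frobenius. ∎

*Proof of Theorem 1.5(2).* A morphism of $F$-isocrystals is determined by its fibres at closed points, and these points lift to classical points of $X_\eta$. Thus étale realization is faithful.

Suppose that $J^{(n)}=J^n$ for all $n$. By internal Hom, it suffices to lift a section $s$ of $T$. Lemma 5.1 gives an invariant section $\sigma$ of $\mathcal D$, which lies in $\mathrm{Fil}^0$ over $X_\eta^{\mathrm{sm}}$. The module $\widehat D/\mathrm{Fil}^0$ is a finite successive extension of tensor products of projective $\mathcal O(X_\eta)$-modules with the modules $J^n/J^{n+1}$. These are torsion free by assumption, so $\sigma\in\mathrm{Fil}^0\widehat D$. The induced section of $T[1/\pi]$ equals $s$ at smooth classical points, hence everywhere.

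Conversely, let $n\ge1$ be minimal with $J^{(n+1)}\ne J^{n+1}$, and pick $\gamma\in J^{(n+1)}\setminus J^{n+1}$. Its partial derivatives lie in $J^{(n)}=J^n$. Take the constant isocrystal with basis $e_1,e_2$ and Frobenius
$$\varphi(e_1)=\pi^{-n-1}e_1,\qquad\varphi(e_2)=e_2.$$
The decomposition $D_{-n-1}=\langle e_1\rangle$, $D_0=\langle e_2+\gamma e_1\rangle$ satisfies Griffiths transversality. It defines a Hodge filtration $\mathrm{Fil}_\gamma$, which differs from the filtration $\mathrm{Fil}_0$ obtained with $\gamma=0$.

The two filtrations agree over $Y$, so they define the same bundles $\mathcal E$. The object $(\mathcal D,\mathrm{Fil}_0)$ is a sum of weakly admissible objects of rank one over $K$, and so has an étale lattice $T$. Thus $T$ is an étale lattice for both filtrations. A lift of $\mathrm{id}_T$ would be the identity of $\mathcal D$, as one sees at closed points. But the identity does not carry $\mathrm{Fil}_\gamma$ into $\mathrm{Fil}_0$. ∎

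### 5.2. Essential surjectivity

*Proof of Theorem 1.5(1).* Each $J^n/J^{n+1}$ is now a vector bundle on $X_\eta$. So étale realization is fully faithful, and we may work locally on $X$. By Theorem 1.4 its values are $E$-crystalline. Conversely, let $T$ be associated with $\mathcal D$. We must extend the Hodge filtration of Lemma 2.4 from $X_\eta^{\mathrm{sm}}$ to $X_\eta$.

The filtration over $Y$ defines a map from $Y$ to a flag bundle of $\bar D=\widehat D/J\widehat D$. Its value at a classical point depends only on the image of that point in $X_\eta$. The reduced image of this map is therefore finite and birational over $X_\eta$, hence isomorphic to it by normality. This gives a filtration of $\bar D$ by subbundles. Lift a splitting of it to a decomposition $\widehat D=\bigoplus D_i$.

We arrange inductively that $D_i\subset\mathrm{Fil}^i+J^n\widehat D$ over $X_\eta^{\mathrm{sm}}$ for all $i$. This holds for $n=1$. The obstruction to passing from $n$ to $n+1$ is a map
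$$D_i\longrightarrow\frac{\mathrm{Fil}^i+J^n\widehat D}{\mathrm{Fil}^i+J^{n+1}\widehat D}=(J^n/J^{n+1})\otimes(\bar D/\mathrm{Fil}^{i-n}\bar D)$$
defined over $X_\eta^{\mathrm{sm}}$. The target is a vector bundle on all of $X_\eta$. On a normal rigid space, sections of vector bundles extend across analytic subsets of codimension at least two [Lüt74]. So the map extends. Lift it to $\gamma_i:D_i\to J^n\widehat D$, and replace $D_i$ by $(1-\gamma_i)D_i$.

After finitely many steps, $D_i\subset\mathrm{Fil}^i$ over $X_\eta^{\mathrm{sm}}$. By graded Nakayama, the filtration $\bigoplus_jJ^{i-j}D_j$ then extends the given one. It is Griffiths transversal, because this can be checked over $X_\eta^{\mathrm{sm}}$, as in §5.1. Its pullback to $Y$ is the filtration of Lemma 2.4. By v-descent its lattice is $T\otimes_{\mathcal O_E}\mathbb B^+_{\mathrm{dR}}$, so $T$ is an étale lattice for it. ∎

### 5.3. Relation with pointwise crystallinity

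**Corollary 5.2.** *If $X$ is regular and flat over $\mathcal O_K$, then $\mathrm{Vect}^{\mathrm{an},\varphi}(X_\Delta)$ is equivalent to the category of $\mathcal O_E$-local systems on $X_\eta$ all of whose classical fibres are $E$-crystalline.*

*Proof.* Let $T$ have $E$-crystalline fibres. Guo's pointwise criterion [Guo26, §1.3] says that, for such $X$, a pointwise crystalline $\mathbf Z_p$-local system is associated with an $F$-isocrystal. Let $\mathcal D'$ be the one attached to $T$. By Theorems 1.4 and 1.5 for $\mathbf Q_p$, it has a Hodge filtration and a compatible action of $E$. Put
$$\mathcal D(S)=\mathcal D'(S)\otimes_{S\otimes_{\mathbf Z_p}E}S[1/\pi],$$
with the $q$-Frobenius.

The curve for $E$ is the base change to $E$ of the curve for $\mathbf Q_p$, and $\mathcal E(\mathcal D')$ with its $E$-action corresponds to $\mathcal E(\mathcal D)$. So $T\otimes_{\mathcal O_E}\mathcal O$ is a modification of $\mathcal E(\mathcal D)$ along $Z\otimes_{\mathbf Q_p}E$.

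Outside the diagonal copy of $Z$, this modification is given by the filtration on the summands of $\mathcal D'|_{X_\eta}$ where the two actions of $E$ differ. That filtration is trivial, by the definition of an $E$-crystalline representation [Pha23, Definition 2.1]. Hence $T$ is associated with $\mathcal D$. The converse was noted in the proof of Lemma 2.4. ∎

## Appendix A. A split cover with a good tuple

We prove Proposition 4.3. The functional $\mu$ is the trace of an exponential on a conormal variety. This is related to the exponentials on spectral varieties in Heuer's $p$-adic Simpson correspondence [Heu25].

Put $H_n=K(\pi_K^{1/q^n})\langle x^{1/q^n}\rangle$. Let $X_\infty$ be the preimage of $X_\eta$ in the corresponding perfectoid polydisc. Zariski closed subsets of affinoid perfectoids are affinoid perfectoid, and restriction of functions has dense image [Sch15, §II.2].

Over $X_\infty$, put $t=e([\pi_K^\flat])\in\mathbb B^+_{\mathrm{dR}}$ and
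$$y_0=\theta\bigl(f([x^\flat])/t\bigr).$$
At every $C$-valued point, the Teichmüller lifts frame $W(\mathcal O_C^\flat)$. Hence $y_0\in\mathbb D(\mathcal O_C)$.

Let $\eta=(\eta_i)$ and $\xi=(\xi_j)$ be variables, and write $\xi\,df=(\sum_j\xi_j\,\partial f_j/\partial x_i)_i$. Put $\varepsilon=p\pi$.

**Lemma A.1.** *For some $n$ there are a tuple $c$ in $H_n$ and an element $\chi'\in H_n[\eta^{1/q^n}]$, homogeneous of degree one in $\eta$, such that*
$$|c-y_0|\le|\varepsilon|,\qquad|\chi'-\langle\xi,c\rangle|\le|\varepsilon|.$$
*These inequalities hold at every point of $X_\infty$, for every $|\xi|\le1$ and every choice of roots of $\eta=\xi\,df$.*

*Proof.* Let $\Omega\subset\operatorname{Spec}\mathcal O(X_\eta)[\eta]$ be the reduced closure of the locus $\eta=\xi\,df$. Let $\Omega'\to\Omega$ be a resolution, and analytify both. On a dense open subset of $\Omega$, the covector $\eta$ is conormal to the smooth locus of $(X_\eta)_{\mathrm{red}}$. So $\sum\eta_i\,dx_i=0$ on $\Omega'$.

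Let $\Omega_\infty$ be the preimage of $\Omega\cap\{|\eta|\le1\}$ in the perfectoid polydisc with coordinates $x,\eta$. Locally on $\Omega'\times_\Omega\Omega_\infty$, smoothness lets us lift the structure map from $\mathcal O_{\Omega'}$ to a continuous $K$-algebra map into $\mathbb B^+_{\mathrm{dR}}/t^2$. Let $\tilde x$ be the image of $x$, and put
$$\chi=\sum\nolimits_i\eta_i\,\theta\bigl(([x_i^\flat]-\tilde x_i)/t\bigr).$$
Two lifts differ by a derivation, which kills $\sum\eta_i\,dx_i$. Hence $\chi$ is well defined.

Its value depends only on the point of $\Omega_\infty$. Indeed, every point of $\Omega'\times_\Omega\Omega'$ lies in a smooth locally closed subspace, and a lift on that subspace gives the same $\tilde x$ for both projections. By v-descent, $\chi\in\mathcal O(\Omega_\infty)$. Since $f(\tilde x)=0$, Taylor's formula gives $\chi=\langle\xi,y_0\rangle$ wherever $\eta=\xi\,df$.

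Approximate $y_0$ by $c$, and $\chi$ by some $\chi''\in H_n[\eta^{1/q^n}]$, both within $|\varepsilon|$. Scale $(\xi,\eta)$ by a parameter $\lambda$ with $|\lambda|\le1$. The resulting polynomial $\chi''-\langle\xi,c\rangle$ in $\lambda^{1/q^n}$ is bounded by $|\varepsilon|$, and so is its coefficient of $\lambda$. Thus the degree one part $\chi'$ of $\chi''$ has the required property. ∎

*Proof of Proposition 4.3.* Let $\operatorname{tr}$ be the normalized trace from $H_n[\eta^{1/q^n}]$ to $H_n[\eta]$. Define an $H_n$-linear map $\mu:H_n[v]\to H_n$ by comparing coefficients of $\eta$ in
$$\mu(\langle\eta,v\rangle^l)=\operatorname{tr}(\chi'^{\,l})\qquad(l\ge0).$$
Substituting $\eta+\xi\,df$ for $\eta$ gives
$$\mu\Bigl(\bigl(\langle\eta,v\rangle+\langle\xi,df(v)-c\rangle\bigr)^l\Bigr)=\operatorname{tr}(\zeta^l),\qquad\zeta=\chi'(\eta+\xi\,df)-\langle\xi,c\rangle.\tag{A.1}$$
Here $\zeta$ lies in the finite free $H_n\langle\xi,\eta\rangle$-algebra obtained by adjoining the roots.

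By Lemma A.1, $|\zeta|\le|\varepsilon|$ on the locus $f=\eta=0$. By quasi-compactness, the same bound holds on $\{|f|,|\eta|\le|\pi|^N\}$ for some $N$. Put $H=H_n\langle f/\pi^N\rangle$. Then the elements $\operatorname{tr}(\zeta^l)/\varepsilon^l$ are bounded in $H\langle\xi,\eta/\pi^N\rangle$.

Multinomial coefficients of degree $l$ divide $p^l$ in $\mathbf Z_p$. Comparing coefficients in (A.1), we find that the elements
$$\mu\Bigl((\pi^{N-1}v)^\alpha\bigl((df(v)-c)/\pi\bigr)^\beta\Bigr)$$
are bounded in $H$, uniformly in the multi-indices $\alpha,\beta$. So $\mu$ extends continuously to
$$Q=H\bigl\langle\pi^{N-1}v,\ (df(v)-c)/\pi\bigr\rangle.$$
Composing with the normalized trace of the finite free extension $H/\mathcal T$ gives the required retraction.

It remains to show that $v$ is good. At every point of $Q/JQ$ we have $|df(v)-y_0|\le|\pi|$, so $df(v)\in\mathbb D(\mathcal O_C)$. Let $B$ be the reduction of $Q/JQ$. The equations
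$$w(d)Y=w(\tilde f),\qquad w_0(Y)=df(v)+f^*$$
have a unique solution in $W(B)$, because all ghost components of $w(d)$ after the zeroth are invertible. By uniqueness, its coordinates are bounded by $1$ at every point. They therefore lie in the ring of definition $B^\circ$.

Choose a ring of definition $B_0$ of $Q/JQ$ that surjects onto $B^\circ$ and contains $df(v)+f^*$ and the image of $\mathcal O(X)$. Lift $Y$ to $W(B_0)$ with this zeroth component. The error $w(\tilde f)-w(d)Y$ is $V(h)$ with $h\in W(\mathfrak n)$, where $\mathfrak n$ is the nilradical of $B_0$.

The ring $B_0[\pi^{-2}\mathfrak n]$ is still a ring of definition. Over it, (4.2) gives $h=F(w(d))h'$ for some $h'$. Then $Y+V(h')$ solves both equations, so $v$ is good. ∎
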